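\documentclass[a4paper,english,fontsize=10pt,parskip=half,abstracton]{scrartcl}
\usepackage{babel}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper,left=20mm,right=20mm,top=30mm,bottom=30mm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\N}{\operatorname{N}}
\newcommand{\dif}{\mathfrak{d}}
\newcommand{\vol}{\mathfrak{v}}
\newcommand{\dd}{\,\mathrm{d}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Adjugate forms and Kitaoka's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing
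\maketitle
\begin{abstract}\noindent
Over a totally real number field of degree at least $500000$, no totally positive definite ternary quadratic lattice is universal. We prove this without assuming that the lattice is free or classical. It follows that only finitely many totally real number fields admit a universal ternary quadratic form. This confirms Kitaoka's Conjecture, which was known for fields of bounded degree. The proof bounds the number of short vectors of a lattice by means of its adjugate form. We also deduce that there are only finitely many totally real fields in which all totally positive multiples of $2$ are sums of three integral squares.
\end{abstract}

\section{Introduction}
Let $K$ be a totally real number field of degree $d$ with ring of integers $\OO=\OO_K$, and let $\OO^+$ be the set of totally positive elements of $\OO$. By a \emph{lattice} we mean a finitely generated $\OO$-submodule $L$ of a totally positive definite quadratic space over $K$. We write $Q$ for the quadratic form, and $B$ for the symmetric bilinear form with $B(x,x)=Q(x)$. The lattice is \emph{integral} if $Q(L)\subseteq\OO$, and \emph{classical} if even $B(L,L)\subseteq\OO$. An integral lattice is \emph{universal} if $\OO^+\subseteq Q(L)$. For local reasons a universal lattice has rank at least $3$. This value occurs, since Maass~\cite{Maass} showed that the sum of three squares is universal over $\QQ(\sqrt5)$.

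Our subject is a conjecture of Kitaoka from the 1990s (see \cite{CKR,KY}). It predicts that universal ternary forms exist over only finitely many fields $K$. Chan, Kim and Raghavan~\cite{CKR} proved that $\QQ(\sqrt2)$, $\QQ(\sqrt3)$ and $\QQ(\sqrt5)$ are the only quadratic fields with a classical example. Without the word ``classical'' there are at most $13$ such quadratic fields \cite{KKPYZ}. Fields of odd degree are ruled out by Hilbert reciprocity (see \cite{EK}). For classical forms the conjecture has also been verified for biquadratic fields \cite{KTZ} and for fields of odd discriminant \cite{KKK}. The most general result known to us is due to Kala and Yatsyna~\cite{KY}, who obtained finiteness in each fixed degree. The remaining task is therefore to bound the degree.

The plan of our proof has a parallel in modular representation theory. Sambale~\cite[Lemma~4 and Theorem~11]{Sambale} bounds the number of characters in a block by studying the adjugate form $\det(C)xC^{-1}x^\textnormal{T}$ of a Cartan matrix $C$. After a change of basis, the minimum of this form is a Gram determinant of corank $1$, and integrality keeps it away from zero. An inequality of Brauer then converts the lower bound on the minimum into an upper bound on the number of characters. We apply a similar scheme to the Gram matrix of a ternary lattice in order to count its short vectors. Brauer's inequality corresponds here to Poisson summation together with an estimate for theta series. That estimate is obtained by the method which Zimmert~\cite{Zimmert} invented to bound regulators.

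The upper bound on the number of vectors is established in the next section. In the last section we show that there are more totally positive integers than vectors which could represent them. For the basic theory of lattices we refer to O'Meara's book \cite[\S\S81--82]{OMeara}. The conjugates of $\alpha\in K$ are denoted by $\alpha_1,\ldots,\alpha_d$, the absolute norm by $\N$, the different by $\dif$, and the root discriminant by $\delta:=\N(\dif)^{1/d}$. Vectors $y\in\RR_{>0}^d$ are multiplied and divided componentwise, and $\overline{y}:=(y_1\cdots y_d)^{1/d}$. Finally, $\psi:=\Gamma'/\Gamma$, and $\gamma=-\psi(1)$ is Euler's constant.

\section{Determinants and theta series}

Since lattices over $\OO$ need not be free, their determinants are ideals. We attach real numbers to them.

\begin{Definition}
Let $L=\mathfrak{a}_1v_1\oplus\ldots\oplus\mathfrak{a}_nv_n$ be a lattice of rank $n\ge1$, where the $\mathfrak{a}_i$ are fractional ideals. Its \emph{volume} is the ideal $\vol(L):=(\mathfrak{a}_1\cdots\mathfrak{a}_n)^2\det(B(v_i,v_j))$. We set
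\[\Delta(L):=\N(\vol(L))^{1/d}\qquad\text{and}\qquad\mu(L):=\min\{\Delta(J):J\subseteq L\text{ is a sublattice of rank }1\}.\]
\end{Definition}

The minimum exists, because all the ideals $\vol(J)$ lie in the fractional ideal generated by $B(L,L)$. Clearly $\N(Q(x))\ge\mu(L)^d$ for $0\ne x\in L$, and $\mu(L)=\Delta(L)$ in rank $1$. The dual lattice is $L^\#:=\{x\in KL:B(x,L)\subseteq\OO\}$. A sublattice $M\subseteq L$ is \emph{primitive} if $M=L\cap KM$. In this case we identify $L/M$ with the orthogonal projection of $L$ to $M^\perp$. We have
\[\Delta(L^\#)=\Delta(L)^{-1},\qquad\Delta(L)=\Delta(M)\Delta(L/M),\qquad\mu(\dif^{-1}L)=\delta^{-2}\mu(L).\]
The number $\Delta(L)\mu(L^\#)$ plays the role of the minimum of the adjugate form. Our first lemma resembles the cofactor argument from \cite[Lemma~4]{Sambale}.

\begin{Lemma}\label{cofactor}
Let $L$ be an integral ternary lattice, and let $M$ be a primitive sublattice of $L^\#$ of rank $k\in\{1,2\}$. Then $\Delta(L)\Delta(M)=\Delta(L\cap M^\perp)$. Moreover,
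\[\Delta(L)\ge\frac14\qquad\text{and}\qquad\Delta(L)\mu(L^\#)\ge\frac14.\]
\end{Lemma}
\begin{proof}
Volumes can be computed after localizing at a prime of $\OO$, and then all lattices are free. Take a basis of $L^\#$ whose first $k$ vectors span $M$. The dual basis is a basis of $L$ whose last $3-k$ vectors span $L\cap M^\perp$. If $C$ is the Gram matrix of the latter basis, then $C^{-1}$ is the Gram matrix of the former. By Jacobi's formula, the product of $\det C$ with the upper left $k\times k$ minor of $C^{-1}$ is the complementary minor of $C$. Hence $\vol(L)\vol(M)=\vol(L\cap M^\perp)$, which gives the first claim.

Write $c_{ii}=a_i$ and $c_{ij}=b_{ij}/2$ for $i\ne j$. Then $a_i$ and $b_{ij}$ are integral, and so is
\[4\det C=4a_1a_2a_3+b_{12}b_{13}b_{23}-a_1b_{23}^2-a_2b_{13}^2-a_3b_{12}^2.\]
Thus $4\vol(L)\subseteq\OO$ and $\Delta(L)\ge1/4$. For $k=1$ the complementary minor is $(4a_2a_3-b_{23}^2)/4$, so that $\Delta(L\cap M^\perp)\ge1/4$. Since $\mu(L^\#)$ is attained by a primitive sublattice, the last claim follows.
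\end{proof}

Both inequalities are sharp, as the form $x^2+\sqrt3xy+y^2+z^2$ over any field containing $\sqrt3$ shows. The value $1/4$ is too small for a direct treatment of rank $3$. We therefore break up $L^\#$ into pieces whose minima are large in relation to their rank.

\begin{Lemma}\label{chain}
Let $L$ be an integral ternary lattice which represents $1$. Then there is a chain of primitive sublattices $0=M_0\subset\ldots\subset M_r=L^\#$ such that every factor $F=M_i/M_{i-1}$ satisfies one of the following:
\begin{enumerate}[(i)]
\item $F$ has rank $1$ and $\Delta(L)\mu(F)\ge1/5$,
\item $F$ has rank $2$ and $\Delta(L)\mu(F)\ge5/4$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Let $v\in L$ with $Q(v)=1$. If $\alpha v\in L$ for some $\alpha\in K$, then $\alpha^2\in\OO$. Hence $L\cap Kv=\OO v$. For $P:=L^\#\cap v^\perp$, Lemma~\ref{cofactor} yields $\Delta(L)\Delta(P)=1$. Consequently $\Delta(L^\#/P)=1$, and $L^\#/P$ satisfies (i) because $\Delta(L)\ge1/4$.

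Let $m:=\Delta(L)\mu(P)$. If $m\ge5/4$, we take the chain $0\subset P\subset L^\#$. Otherwise choose a primitive sublattice $J\subseteq P$ of rank $1$ with $\Delta(J)=\mu(P)$. By Lemma~\ref{cofactor} we have $\Delta(L)\Delta(J)\ge1/4$ and
\[\Delta(L)\Delta(P/J)=\frac{1}{\Delta(J)}=\frac{\Delta(L)}{m}>\frac15.\]
So the chain $0\subset J\subset P\subset L^\#$ has the required property.
\end{proof}

We count the vectors of a lattice $L$ of rank $n$ with the theta series
\[\theta_L(y):=\sum_{x\in L}\exp\Bigl(-\pi\sum_{j=1}^dy_jQ(x)_j\Bigr)\qquad(y\in\RR_{>0}^d).\]
With respect to the form $\sum y_jQ(x)_j$, the group $L$ is a Euclidean lattice of rank $nd$ and covolume $(\delta^n\overline{y}^n\Delta(L))^{d/2}$. Its Euclidean dual is $y^{-1}L^*$ where $L^*:=\dif^{-1}L^\#$. Hence Poisson summation gives
\begin{equation}\label{poisson}
\theta_L(y)=\bigl(\delta^n\overline{y}^n\Delta(L)\bigr)^{-d/2}\theta_{L^*}(y^{-1}).
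\end{equation}
Poisson summation also shows that the sum of a centered Gaussian over a translate of a Euclidean lattice is at most its sum over the lattice itself. Applying this to the cosets of a primitive sublattice $M\subseteq L$, we get
\begin{equation}\label{split}
\theta_L(y)\le\theta_M(y)\theta_{L/M}(y).
\end{equation}

By Dirichlet's unit theorem, the group
\[T:=\{h\in\RR_{>0}^d:\overline{h}=1\}\big/\{(\epsilon_1^2,\ldots,\epsilon_d^2):\epsilon\in\OO^\times\}\]
is a compact torus. We give it the Haar measure of total mass $1$. Since $\theta_L$ is invariant under squares of units, we may define
\[\Theta_L(t):=\int_T\theta_L(th)\dd h\qquad(t>0).\]
The map $h\mapsto h^k$ preserves the measure for every integer $k\ne0$. Therefore $\int_T\theta_L(yh^k)\dd h=\Theta_L(\overline{y})$ for all $y\in\RR_{>0}^d$.

The next result bounds $\Theta_L$ in terms of $\mu(L)$, with no reference to the discriminant of $K$. In rank $1$ it is essentially Zimmert's inequality between partial zeta functions and the regulator. The proof, including the choice of the kernel, follows \cite{Zimmert}. We give it in full, because we need rank $2$ as well.

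\begin{Proposition}\label{zimmert}
Let $d\ge2$, let $L$ be a lattice of rank $n\ge1$, and let $s>n$. Then for all $t>0$ we have
\[\Theta_L(t)-1\le s\exp\Bigl(2s+\frac{2s}{s-n}\Bigr)\Bigl(\frac{c(s)}{t\mu(L)}\Bigr)^{sd/2}\qquad\text{where}\qquad c(s):=\frac{e^{2\psi(s/2)}}{\pi}\Bigl(\frac{\Gamma(s/2)}{\Gamma(s)}\Bigr)^{2/s}.\]
\end{Proposition}
\begin{proof}
We begin with Hecke's functional equation. Put $f_L(u):=\Theta_L(u^{2/d})$ and $V:=(\delta^n\Delta(L))^{d/2}$. The function $f_L-1$ is positive and decreasing, and it decays faster than any power of $u$. By \eqref{poisson}, $f_L(u)=V^{-1}u^{-n}f_{L^*}(1/u)$. Hence for $\Re z>n$,
\begin{align*}
\xi_L(z):={}&\int_0^\infty(f_L(u)-1)u^z\frac{\mathrm{d}u}{u}\\
={}&\int_1^\infty\Bigl((f_L(u)-1)u^z+\frac{f_{L^*}(u)-1}{V}u^{n-z}\Bigr)\frac{\mathrm{d}u}{u}-\frac1z+\frac{1}{V(z-n)}.
\end{align*}
The second expression continues $\xi_L$ to the complex plane, with simple poles at $0$ and $n$ only. The residue at $0$ is $-1$. Away from the poles, $\xi_L$ is bounded in every vertical strip, and $\xi_L(z)=V^{-1}\xi_{L^*}(n-z)$. Unfolding the integral over $T$, we obtain for $\Re z>n$ that
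\[\xi_L(z)=\bigl(\pi^{-z/2}\Gamma(z/2)\bigr)^dZ_L(z),\qquad Z_L(z):=\kappa\sum_{x\in(L\setminus\{0\})/\OO^\times}\N(Q(x))^{-z/2}.\]
Here $\kappa>0$ depends only on $K$. Its value will not be needed.

Let $n<b<s$ and $X>0$. We consider the functions
\[\Phi(z):=\frac{X^{-z}\xi_L(z)}{\Gamma(s-z/2)^d},\qquad\rho(z):=\frac{z-n}{2s-n-z},\qquad R(z):=\frac{\rho(z)}{(z-b)(2s-b-z)}\]
and the integrals $I(\sigma):=\frac{1}{2\pi i}\int_{\Re z=\sigma}\Phi(z)R(z)\dd z$ for $\sigma\in\{-1,s\}$.

Suppose first that $\Re z=s$. Then $s-z/2$ is the complex conjugate of $z/2$, and so $|\Phi(z)|\le\Phi(s)$. Moreover, $|\rho(z)|=1$ and $(z-b)(2s-b-z)=(s-b)^2+(\Im z)^2$. This gives
\begin{equation}\label{right}
|I(s)|\le\frac{\Phi(s)}{2(s-b)}.
\end{equation}

Now suppose that $\Re z=-1$. Set $v:=(n-z)/2$ and $\lambda:=s-n/2>1/2$. By the functional equation,
\[\Phi(z)=\frac{X^{2v-n}}{V\pi^{dv}}Z_{L^*}(2v)\Bigl(\frac{\Gamma(v)}{\Gamma(v+\lambda)}\Bigr)^d,\qquad R(z)=\frac{v}{(v+s-n)(2v+b-n)(2v+2s-b-n)}.\]
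Let $\mathcal{P}$ be the set of functions on the line $\Re v=(n+1)/2$ which are given by an absolutely convergent integral $\int_\RR e^{-vw}\dd\nu(w)$ with a non-negative measure $\nu$. These functions are bounded, and $\mathcal{P}$ is closed under products. It contains $a^v$ and $1/(v+a)$ for $a>0$, as well as $Z_{L^*}(2v)$. By the beta integral it contains $\Gamma(v+a)/\Gamma(v+a')$ for $0\le a<a'$. In particular, $\Phi$ is bounded on our line. Gauss's evaluation of the hypergeometric series at $1$ shows that also
\[\frac{v\Gamma(v)^2}{\Gamma(v+\frac12)^2}=\sum_{k=0}^\infty\frac{\Gamma(k+\frac12)^2}{\pi\,k!}\cdot\frac{1}{(v+1)\cdots(v+k)}\in\mathcal{P}.\]
Since $d\ge2$, we conclude that
\[v\Bigl(\frac{\Gamma(v)}{\Gamma(v+\lambda)}\Bigr)^d=\frac{v\Gamma(v)^2}{\Gamma(v+\frac12)^2}\Bigl(\frac{\Gamma(v+\frac12)}{\Gamma(v+\lambda)}\Bigr)^2\Bigl(\frac{\Gamma(v)}{\Gamma(v+\lambda)}\Bigr)^{d-2}\in\mathcal{P}.\]
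Thus $\Phi R\in\mathcal{P}$. As a function of $\Im z$, the product $\Phi R$ is therefore the Fourier transform of a finite non-negative measure. It is integrable, because $R(z)=O(|z|^{-2})$. By Fourier inversion, $I(-1)\ge0$.

In the two half-strips given by $-1\le\Re z\le s$ and $\lvert\Im z\rvert\ge1$, the function $\Phi$ grows at most exponentially by Stirling's formula. It is bounded on their boundaries, and hence bounded throughout by the Phragm\'en--Lindel\"of principle. So we may move the line of integration. The pole at $n$ is cancelled by $\rho$, and the residues at $0$ and $b$ give
\[0\le I(-1)=I(s)+\frac{R(0)}{\Gamma(s)^d}-\frac{\rho(b)\Phi(b)}{2(s-b)}.\]
Here $R(0)=n/((2s-n)b(2s-b))\le1$. We insert \eqref{right}, observe that $\rho(s)=1$, and let $b$ tend to $s$. The result is
\begin{equation}\label{derivative}
-(\rho\Phi)'(s)\le2\Gamma(s)^{-d}.
\end{equation}
At this point the minimum enters. From $\N(Q(x))\ge\mu(L)^d$ we get $Z_L'(s)/Z_L(s)\le-\frac d2\log\mu(L)$. Therefore
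\[-\frac{(\rho\Phi)'(s)}{\Phi(s)}\ge\log X-\frac{2}{s-n}-d\,\psi(s/2)+\frac d2\log(\pi\mu(L)).\]
Choose $X$ such that the right hand side equals $2$. Then \eqref{derivative} implies $\Phi(s)\le\Gamma(s)^{-d}$, that is,
\[\xi_L(s)\le X^s\Bigl(\frac{\Gamma(s/2)}{\Gamma(s)}\Bigr)^d=\exp\Bigl(2s+\frac{2s}{s-n}\Bigr)\Bigl(\frac{c(s)}{\mu(L)}\Bigr)^{sd/2}.\]
Finally, $(f_L(u)-1)u^s\le s\,\xi_L(s)$ for all $u>0$, since $f_L$ is decreasing. The claim follows with $u=t^{d/2}$.
\end{proof}

For the rest of the paper let $A:=e^{1005}$.

\begin{Corollary}\label{numbers}
Let $d\ge2$ and $t>0$.
\begin{enumerate}[(i)]
\item If $L$ has rank $1$, then $\Theta_L(t)-1\le\frac A2(50t\mu(L))^{-0.501d}$. In particular, $\Theta_L(t)\le A$ if $t\mu(L)\ge1/50$.
\item If $L$ has rank $2$ and $t\mu(L)\ge1/8$, then $\Theta_L(t)\le A$.
\item We have $\delta\ge50A^{-2/d}$.
\end{enumerate}
\end{Corollary}
\begin{proof}
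The function $\Gamma(s/2)/\Gamma(s)=2^{1-s}\sqrt\pi/\Gamma((s+1)/2)$ decreases for $s\ge1$. Its values at $1$ and $2$ are $\sqrt\pi$ and $1$. Moreover, $\psi$ is concave with $\psi(1/2)=-\gamma-2\log2$, $\psi'(1/2)=\pi^2/2$ and $\psi'(1)=\pi^2/6$. Hence
\begin{align*}
\log c(1.002)&\le-2\gamma-4\log2+\pi^2/1000<-3.917<-\log50,\\
\log c(2.1)&\le-\log\pi-2\gamma+\pi^2/60<-2.13<-\log8.
\end{align*}
For $(n,s)=(1,1.002)$ and $(n,s)=(2,2.1)$ we have $s\exp(2s+2s/(s-n))<e^{1004.1}<A/2$. Thus (i) and (ii) follow from Proposition~\ref{zimmert}. For (iii) let $L=\OO$ with $Q(x)=x^2$. Then \eqref{poisson} and (i) yield $(50/\delta)^{d/2}\le\Theta_L(1/50)\le A$.
\end{proof}

Part (iii) is weaker than the known discriminant bounds, but it suffices here. We can now count the vectors of a ternary lattice.

\begin{Theorem}\label{upper}
Let $d\ge2$, let $L$ be an integral ternary lattice which represents $1$, and let $t:=10/(\delta^2\Delta(L))$. Then
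\[\theta_L(th)\le(12A)^3(10\,\delta t^2)^{-d/2}\]
for all $h\in T$ outside a set of measure at most $1/4$.
\end{Theorem}
\begin{proof}
We multiply the chain of Lemma~\ref{chain} by $\dif^{-1}$. This gives a chain of primitive sublattices of $L^*$ with at most three factors $\dif^{-1}F$. The number
\[t^{-1}\mu(\dif^{-1}F)=\frac{\Delta(L)\mu(F)}{10}\]
is at least $1/50$ if $F$ has rank $1$, and at least $1/8$ if $F$ has rank $2$. By Corollary~\ref{numbers}, the mean of $\theta_{\dif^{-1}F}(t^{-1}h^{-1})$ over $T$ is at most $A$. So this function exceeds $12A$ only on a set of measure at most $1/12$. Outside the union of these sets, \eqref{split} shows that $\theta_{L^*}(t^{-1}h^{-1})\le(12A)^3$. Since $\delta^3t^3\Delta(L)=10\,\delta t^2$, the claim follows from \eqref{poisson}.
\end{proof}

\section{Universal ternary lattices}

In this section we compare $\theta_L$ with the corresponding sum over the totally positive integers,
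\[S(y):=\sum_{\alpha\in\OO^+}\exp\Bigl(-\pi\sum_{j=1}^dy_j\alpha_j\Bigr)\qquad(y\in\RR_{>0}^d).\]
Replacing the sum by an integral suggests the value $(\pi^2\delta\overline{y}^2)^{-d/2}$. We show that at least half of this value is attained in the range of Theorem~\ref{upper}.

\begin{Proposition}\label{lower}
Let $d\ge500000$ and $0<t\le40/\delta^2$. Then
\[S(th)\ge\frac12(\pi^2\delta t^2)^{-d/2}\]
for all $h\in T$ outside a set of measure at most $1/4$.
\end{Proposition}
\begin{proof}
Let $f(x):=xe^{-x}$ for $x\ge0$ and $f(x):=0$ for $x<0$. For $w\in\RR_{>0}^d$ we put
\[G(w):=\delta^{d/2}\sum_{\alpha\in\OO}\prod_{j=1}^dw_jf(w_j\alpha_j)\ge0.\]
Since $e^{-x}=\int_0^1u^{-1}f(x/u)\dd u$ for $x>0$, we have
\begin{equation}\label{mixture}
(\pi^2\delta t^2)^{d/2}S(th)=\int_{(0,1]^d}G(\pi th/u)\dd u.
\end{equation}
The function $f$ is continuous and decays exponentially, and its Fourier transform is $(1+2\pi i\xi)^{-2}$. By Poisson summation, $G(w)=\sum_{\beta\in\dif^{-1}}\prod_j(1+2\pi i\beta_j/w_j)^{-2}$. This series converges absolutely, because the number of points of $\dif^{-1}$ in a translate of the unit cube is bounded. Hence $G(w)\ge1-E(w)$ where
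\[E(w):=\sum_{0\ne\beta\in\dif^{-1}}\prod_{j=1}^d\frac{1}{1+4\pi^2\beta_j^2/w_j^2}=\int_{\RR_{>0}^d}\bigl(\theta_J(4\pi g/w^2)-1\bigr)e^{-g_1-\ldots-g_d}\dd g.\]
Here $J$ is the lattice $\dif^{-1}$ with $Q(x)=x^2$, so that $\mu(J)=\delta^{-2}$. Suppose that $\overline{w}\delta\le10$. Then Corollary~\ref{numbers}(i) and $\Gamma(0.499)<2$ imply
\begin{equation}\label{error}
\begin{split}
\int_TE(wh)\dd h&\le\frac A2\int_{\RR_{>0}^d}\Bigl(\frac{200\pi\overline{g}}{\overline{w}^2\delta^2}\Bigr)^{-0.501d}e^{-g_1-\ldots-g_d}\dd g\\
&\le\frac A2\Bigl(\frac{\Gamma(0.499)}{\sqrt{2\pi}}\Bigr)^d\le\frac A2\Bigl(\frac45\Bigr)^d<\frac1{16}.
\end{split}
\end{equation}

Let $W:=\{u\in(0,1]^d:\overline{u}\ge1/3\}$. On the unit cube, the function $-\log\overline{u}$ has mean $1$ and variance $1/d$. By Chebyshev's inequality, $W$ has volume at least $1-d^{-1}(\log3-1)^{-2}>3/4$. Corollary~\ref{numbers}(iii) gives $\delta>40$. For $u\in W$ and $w:=\pi t/u$ it follows that $\overline{w}\delta\le120\pi/\delta<10$. Thus by \eqref{error}, the mean of $\int_WE(\pi th/u)\dd u$ over $h\in T$ is less than $1/16$. Outside a set of measure at most $1/4$, this integral is therefore at most $1/4$. For such $h$ the right hand side of \eqref{mixture} is at least
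\[\int_W\bigl(1-E(\pi th/u)\bigr)\dd u\ge\frac34-\frac14=\frac12.\qedhere\]
\end{proof}

Our main result now comes down to the inequality $\pi^2<10$.

\begin{Theorem}\label{main}
If a totally real number field of degree $d$ admits a universal ternary lattice, then $d<500000$.
\end{Theorem}
\begin{proof}
Assume that $L$ is a universal ternary lattice and $d\ge500000$. Then $L$ represents $1$, and $S(y)\le\theta_L(y)$ for all $y$. By Lemma~\ref{cofactor}, $t:=10/(\delta^2\Delta(L))\le40/\delta^2$. Hence there is some $h\in T$ for which the inequalities of Theorem~\ref{upper} and Proposition~\ref{lower} both hold. Comparing them, we obtain
\[\Bigl(\frac{10}{\pi^2}\Bigr)^{d/2}\le2(12A)^3<e^{3024}.\]
Since $\log(10/\pi^2)>0.013$, this forces $d<466000$, a contradiction.
\end{proof}

The constants were chosen for simplicity, and the bound on $d$ is certainly far from the truth. On the other hand, there is not much room in the analytic input. For lattices with $\Delta(L)=1/4$ our argument needs $c(1)^{-1}>4\pi^2=39.47\ldots$, and Zimmert's method provides $c(1)^{-1}=16e^{2\gamma}=50.75\ldots$.

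It remains to deal with fields of bounded degree. This was done by Kala and Yatsyna. We include a proof along their lines, in order to have the statement for exactly our class of lattices.

\begin{Proposition}[Kala--Yatsyna~\cite{KY}]\label{fixed}
For every $d$, only finitely many totally real fields of degree $d$ admit a universal ternary lattice.
\end{Proposition}
\begin{proof}
Assume that $\mathcal{K}$ is an infinite set of such fields $K\subseteq\RR$, with universal ternary lattices $L_K$. Among the fields which lie in infinitely many members of $\mathcal{K}$, choose $F$ of maximal degree. We may assume that $F\subsetneq K$ for all $K\in\mathcal{K}$. Let $\|\beta\|$ denote the largest absolute value of a conjugate of $\beta$. There are only finitely many algebraic integers $\beta$ of degree at most $d$ with $\|\beta\|$ below a given bound. By the choice of $F$, each of those outside $F$ lies in only finitely many members of $\mathcal{K}$. Hence
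\[m_K:=\min\{\|\beta\|:\beta\in\OO_K\setminus F\}\]
tends to infinity as $K$ runs through $\mathcal{K}$.

We claim that for $r=1,2,3$, after passing to an infinite subset of $\mathcal{K}$, there is an invertible matrix $C\in F^{r\times r}$ which is the Gram matrix of vectors $v_1,\ldots,v_r\in L_K$ for every $K\in\mathcal{K}$. For $r=1$ take $C=(1)$. Suppose that $C$ has been found for some $r\le2$. Its values over $F$ are among those of a form $a(x^2+by^2)$ with totally positive $a,b\in F$. At a prime which is inert in $F(\sqrt{-b})$, the valuations of all non-zero values have the same parity. So some $\alpha\in\OO_F^+$ is not represented by $C$ over $F$.

Choose $v\in L_K$ with $Q(v)=\alpha$. By the Cauchy--Schwarz inequality, the conjugates of the integers $2B(v,v_i)$ are bounded independently of $K$. After shrinking $\mathcal{K}$, these integers lie in $F$ and do not depend on $K$. If $v$ were a linear combination of the $v_i$, the coefficients would lie in $F$, contrary to the choice of $\alpha$. Thus we may take $v_{r+1}:=v$, and the claim follows.

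Now let $r=3$ and $K\in\mathcal{K}$. Choose $\beta\in\OO_K\setminus F$ with $\|\beta\|=m_K\ge1$. Then $\alpha:=\beta+\lfloor m_K\rfloor+1$ is totally positive, $\alpha\notin F$ and $\|\alpha\|\le3m_K$. Write $\alpha=Q(x)$ with $x\in L_K$, and let $q:=(2B(x,v_i))_i\in\OO_K^3$. Since $4\alpha=qC^{-1}q^\textnormal{T}$, some entry $2B(x,v_i)$ of $q$ lies outside $F$. Therefore
\[m_K^2\le\|2B(x,v_i)\|^2\le4\|\alpha\|\|c_{ii}\|\le12m_K\|c_{ii}\|.\]
Hence $m_K$ is bounded, a contradiction.
\end{proof}

\begin{Corollary}[Kitaoka's Conjecture]\label{kitaoka}
Only finitely many totally real number fields admit a universal ternary lattice. In particular, only finitely many of them admit a universal totally positive definite ternary quadratic form, classical or not.
\end{Corollary}
\begin{proof}
Combine Theorem~\ref{main} and Proposition~\ref{fixed}.
\end{proof}

Since non-classical lattices are allowed in Corollary~\ref{kitaoka}, we get a stronger statement for the classical ones.

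\begin{Corollary}
Only finitely many totally real number fields admit a classical ternary lattice which represents every element of $2\OO^+$. In particular, there are only finitely many in which every element of $2\OO^+$ is a sum of three squares in $\OO$.
\end{Corollary}
\begin{proof}
Let $L$ be such a lattice. As $L$ is classical, $L_0:=\{x\in L:Q(x)\in2\OO\}$ is a sublattice containing $2L$. With the form $Q/2$ it is a universal ternary lattice, and Corollary~\ref{kitaoka} applies.
\end{proof}

We close with a remark on larger ranks. For $t$ of order $\delta^{-2}$, the factor in \eqref{poisson} contains the power $\delta^{nd/2}$, whereas the bound in Proposition~\ref{lower} contains $\delta^{3d/2}$. The discriminant cancels only for $n=3$, so our argument gives no information for $n\ge4$. Some restriction on the rank is necessary, since Kim~\cite{Kim} constructed universal forms of rank $8$ over infinitely many real quadratic fields.

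\end{document}
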